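\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title[Hardy's Uncertainty Principle with critical potentials]{The sharp Hardy Uncertainty Principle for Schr\"odinger evolutions with critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hardy's uncertainty principle, with the sharp constant, for Schr\"odinger equations with singular time-dependent potentials in the scale invariant Lebesgue spaces. The equation and the Gaussian decay are needed only in a half-space. In this one-sided form the constant is exact for each potential: at the threshold and below it, there is always an infinite-dimensional space of solutions. The uniqueness theorem applies to the mass-critical and energy-critical non-linear equations, with data in $L^2$ and $H^1$ respectively. The proof is an analytic continuation in the parameter of the conformal transformation.
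\end{abstract}
\maketitle

\section{Introduction}

This paper is about the Schr\"odinger evolutions
\begin{equation}\label{E:eq}
\partial_tu=i\left(\triangle u+V(x,t)u\right),\ \text{in}\ \Omega\times[0,T],
\end{equation}
where $\Omega$ is $\Rn$ or a half-space $\{x_1>c\}$, and the complex-valued potential $V$ may be unbounded. The question is how fast a nonzero solution can decay at both ends of the time interval. For Gaussian decay in one direction, we give the exact answer for every potential in the scale invariant Lebesgue classes.

The model is Hardy's theorem \cite{Ha} on a function and its Fourier transform,
\[
\hat f(\xi)=(2\pi)^{-\frac n2}\int_{\Rn}e^{-i\xi\cdot x}f(x)\,dx .
\]
It says that $e^{|x|^2/\beta^2}f$ and $e^{4|\xi|^2/\alpha^2}\hat f$ cannot both be bounded when $\alpha\beta<4$, unless $f\equiv0$. Up to unimodular factors and a dilation, $e^{iT\triangle}$ is the Fourier transform, so this is a statement about free waves at two times. After the non-sharp results in \cite{EKPV06} and \cite{EKPV08}, Escauriaza, Kenig, Ponce and Vega \cite{EKPV10} proved the following:

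\smallskip
\emph{Let $u\in C([0,T],L^2(\Rn))$ solve \eqref{E:eq} in $\Rn\times[0,T]$, with}
\begin{equation}\label{E:old}
V\in L^\infty(\Rn\times[0,T]),\qquad \lim_{R\to+\infty}\|V\|_{L^1([0,T],L^\infty(\Rn\setminus B_R))}=0 .
\end{equation}
\emph{If $e^{|x|^2/\beta^2}u(0)$ and $e^{|x|^2/\alpha^2}u(T)$ are in $L^2(\Rn)$ and $T/\alpha\beta>1/4$, then $u\equiv0$.}
\smallskip

They also treated real, bounded, time-independent potentials without decay, a case not considered here. They deduced uniqueness for $H^k$ solutions of non-linear equations, $k>n/2$, and they found a complex potential for which the statement fails when $T/\alpha\beta=1/4$. A real one was given by Fu and Sun \cite{FS}. Their method, based on logarithmic convexity in $L^2$, has been extended to magnetic, non-elliptic and variable coefficient operators and to manifolds \cite{CF}, \cite{Je}, \cite{FLY}, \cite{FSWZZ}, \cite{MSZ}. There is also a half-space version without the sharp constant \cite[\S5]{EKPV12}. To our knowledge, the potential is locally bounded in all these works.

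For singular potentials, the known results ask much more of the solution. Following Zhang \cite{Zh} and Kenig, Ponce and Vega \cite{KPV}, Ionescu and Kenig \cite{IK} obtained uniqueness for potentials in scale invariant spaces such as $L^{\frac{n+2}2}(\Rn\times[0,T])$ and $C([0,T],L^{\frac n2}(\Rn))$, when $u(0)$ and $u(T)$ \emph{vanish} in a half-space. We know of no form of Hardy's theorem for these classes, with any constant.

We prove the sharp one, together with its converse. Fix exponents
\begin{equation}\label{E:exp}
\frac2p+\frac nm=2,\qquad 1<p\le\infty,\quad 1<m<\infty,
\end{equation}
and set $q=2p'$, $r=2m'$. Then $2/q+n/r=n/2$, so $(q,r)$ is a Strichartz pair. Write $L^pL^m$ for $L^p([0,T],L^m(\Omega))$ and define
\[
X(\Omega)=C([0,T],L^2(\Omega))\cap L^qL^r,\qquad Y(\Omega)=L^1L^\infty+L^pL^m .
\]
Let $\V(\Omega)$ be the closure in $Y(\Omega)$ of the bounded functions which vanish for large $|x_1|$. This linear space contains the potentials in \eqref{E:old}. It contains all of $L^pL^m$ when $p<\infty$, and $C([0,T],L^{\frac n2}(\Omega))$ when $p=\infty$, $n\ge3$. Coulomb potentials in $\R^3$ whose centers move along bounded measurable paths are an example.

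By a solution we mean a function in $X(\Omega)$ which satisfies \eqref{E:eq} in the sense of distributions in $\Omega\times(0,T)$. No boundary condition is imposed. When $\Omega=\Rn$ and $V$ is bounded, the condition $u\in L^qL^r$ is automatic. With $x_+=\max\{x_1,0\}$ and $\alpha,\beta>0$, set
\[
M(u)=\|e^{x_+^2/\beta^2}u(0)\|_{L^2(\Omega)}+\|e^{x_+^2/\alpha^2}u(T)\|_{L^2(\Omega)} .
\]

\begin{theorem}\label{T:1}
Let $\Omega$ be $\Rn$ or $\{x_1>c\}$, let $V\in\V(\Omega)$ and let $u\in X(\Omega)$ solve \eqref{E:eq}. If $M(u)<+\infty$ and $T/\alpha\beta>1/4$, then $u\equiv0$ in $\Omega\times[0,T]$.
\end{theorem}

\begin{theorem}\label{T:2}
Let $T/\alpha\beta\le1/4$. Then, for every $V\in\V(\Rn)$, the solutions $u\in X(\Rn)$ of \eqref{E:eq} with $M(u)<+\infty$ form an infinite-dimensional space.
\end{theorem}

Thus no potential in $\V$, whatever its size, moves the threshold in either direction. The one-sided weight matters in Theorem \ref{T:2}: with two-sided weights, $V\equiv0$ and $T/\alpha\beta=1/4$, the only solution is zero \cite{CP}.

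The range $m\ge n/2$ in \eqref{E:exp} cannot be enlarged when $n\ge3$. Indeed, for $m<n/2$ there are potentials in $L^m(\Rn)$ for which $\triangle u+Vu=0$ has a nonzero compactly supported solution \cite{KoTa}.

The proof also gives the decay at intermediate times. Consider the closed discs
\begin{equation}\label{E:discs}
K_0=\left\{z\in\C:\left|z-\tfrac{i\beta^2}8\right|\le\tfrac{\beta^2}8\right\},\qquad
K_T=\left\{z\in\C:\left|z-T-\tfrac{i\alpha^2}8\right|\le\tfrac{\alpha^2}8\right\}.
\end{equation}
They are tangent to the real line at $0$ and $T$, and they are disjoint exactly when $T/\alpha\beta>1/4$.

\begin{theorem}\label{T:3}
Let $T/\alpha\beta\le1/4$, let $z_*$ be the highest point of $\partial K_0\cap\partial K_T$ and set $a(t)=\im z_*/(4|t-z_*|^2)$. If $V\in\V(\Rn)$ and $u\in X(\Rn)$ solves \eqref{E:eq}, then
\[
\sup_{[0,T]}\|e^{a(t)x_+^2}u(t)\|_{L^2(\Rn)}+\|e^{a(t)x_+^2}u\|_{L^qL^r}\le N\,M(u),
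\]
with $N$ independent of $u$.
\end{theorem}

Here $1/a$ is the quadratic polynomial with the least leading coefficient among those which have discriminant $-64$ and take the values $\beta^2$, $\alpha^2$ at $0$, $T$. Hence $a$ is the optimal rate found for bounded potentials in \cite[Theorem 3]{EKPV10}.

Next, consider the non-linear equations
\begin{equation}\label{E:nls}
\partial_tu=i\left(\triangle u+\F(u)\right),\ \text{in}\ \Rn\times[0,T],
\end{equation}
where $\F:\C\to\C$ is $C^1$ in the real sense and, for some $\sigma\ge4/n$,
\[
\F(0)=0,\qquad D\F(0)=0,\qquad |D\F(u)|\le N(1+|u|^\sigma).
\]
Solutions are taken in the class
\begin{equation}\label{E:class}
C([0,T],L^2(\Rn))\cap L^{2+\frac4n}(\Rn\times[0,T])\cap L^{\frac{\sigma(n+2)}2}(\Rn\times[0,T]).
\end{equation}

\begin{theorem}\label{T:4}
If $u_1$ and $u_2$ solve \eqref{E:nls}, $M(u_1-u_2)<+\infty$ and $T/\alpha\beta>1/4$, then $u_1\equiv u_2$.

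Conversely, if $\sigma=4/n$ and $T/\alpha\beta\le1/4$, then for every solution $u_1$ there is a solution $u_2\not\equiv u_1$ with $M(u_1-u_2)<+\infty$.
\end{theorem}

For $\F(u)=\pm|u|^\kappa u$, take $\sigma=\max\{\kappa,4/n\}$. Then \eqref{E:class} contains the solutions given by the local theory \cite{CW}, \cite{Ca} for $L^2$ data when $0<\kappa\le4/n$, and for $H^1$ data when $(n-2)\kappa\le4$. Both critical powers are included. One of the two times may also be infinite, see Remark \ref{R:scat}.

We now outline the proof of Theorem \ref{T:1}. For complex $z$, set
\begin{equation}\label{E:g}
g_z(x,t)=e^{\frac{ix_1^2}{4(t-z)}},\qquad a_z(t)=\frac{\im z}{4|t-z|^2},\qquad\text{so that}\quad |g_z|=e^{-a_z(t)x_1^2}.
\end{equation}
We want to bound $u/g_z$ in $x_1>0$ as $z$ tends to a point $t_0\in(0,T)$ from above, because then $a_z(t_0)\to+\infty$. As stressed in \cite{EKPV10}, the main difficulty in such an argument is to know that the weighted norms are finite at all.

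For real $z>T$ there is no difficulty, since $|g_z|=1$. For these $z$ we write an integral equation for $u/g_z$ which involves the data at both times. Its kernel, when evaluated in $x_1>0$, extends holomorphically in $z$ to the upper half-plane, and we show that it satisfies the Strichartz estimates \emph{uniformly in $z$}. The potential is small for large $x_1$, so a Neumann series solves the equation. The sum is holomorphic wherever the data are, that is, outside $K_0\cup K_T$. By analytic continuation it equals $u/g_z$ in the unbounded component of that region. When $T/\alpha\beta>1/4$, we can pass between the two discs and reach $(0,T)$.

Several ingredients come from earlier work. Integrating one half of the frequencies forward in time and the other half backward is the idea used for linear weights in \cite{KPV}. Two discs in a plane of complex times appear in the proof of Hardy's theorem for free waves by Fern\'andez-Bertolin and Malinnikova \cite{FM}, which is related to the second proof in \cite{Ha}. There the solution itself is continued in time, which is not possible for our potentials. Uncertainty principles on half-lines for the Fourier transform are in Nazarov's paper \cite{Na}. The case $p=\infty$ uses the argument of Keel and Tao \cite{KT}. The solutions in Theorem \ref{T:2} are Gaussian analogues of the complex geometrical optics solutions of \cite{SU}.

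\section{Some Lemmas}

We write $x=(x_1,x')$, $\Rn_+=\{x_1>0\}$, $\triangle'$ for the Laplacian in $x'$ and $\|\cdot\|$ for the norm of $L^2(\Rn)$. Set $X=X(\Rn)$, $Y=Y(\Rn)$ and, on $\Rn\times[0,T]$,
\[
Z=L^1L^2+L^{q'}L^{r'} .
\]
The space $C_0^\infty(\Rn\times(0,T))$ is dense in $Z$, and $Z\subset L^1H^{-1}$ by Sobolev's inequality. H\"older's inequality gives
\begin{equation}\label{E:holder}
\|Vu\|_Z\le\|V\|_Y\|u\|_X .
\end{equation}
The Strichartz estimates \cite{KT} state that $h\mapsto e^{it\triangle}h$ is bounded from $L^2$ to $X$, and that $F\mapsto\int_0^te^{i(t-s)\triangle}F(s)\,ds$ is bounded from $Z$ to $X$, with norms depending only on $n$ and $m$.

For $\rho\in\C\setminus(-\infty,0]$, let $\omega_\rho$ be the Poisson measure on $\R$,
\[
d\omega_\rho(b)=\frac{|\im\rho|}{\pi|b-\rho|^2}\,db ,
\]
understood as the unit mass at $\rho$ when $\rho>0$. Observe that $\omega_{\bar\rho}=\omega_\rho$.

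\begin{lemma}\label{L:poisson}
Let $c_j\in\C$ and $\kappa_j\ge0$ be finitely many numbers, with $\kappa=\sum\kappa_j<1$. Then
\[
\int_\R\prod_j|b-c_j|^{-\kappa_j}\,d\omega_\rho(b)\le N_\kappa\prod_j|\rho-c_j|^{-\kappa_j}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality it is enough to consider one factor, $|b-c|^{-\kappa}$. The case of real $\rho$ is trivial. Otherwise, a real affine change of variables reduces to $\rho=\pm i$, and it suffices to see that
\[
\int_\R|b-c|^{-\kappa}\frac{db}{1+b^2}\le N_\kappa(1+|c|)^{-\kappa}.
\]
This is clear for $|c|\le2$. For $|c|>2$, the set $|b-c|\ge|c|/2$ contributes at most $N|c|^{-\kappa}$. On its complement $|b|>|c|/2$, and the contribution is at most $N_\kappa|c|^{-2}|c|^{1-\kappa}$.
\end{proof}

Let $\Hh=\{\im z>0\}$ and $J=(T,+\infty)$. For $z\in\Hh\cup J$ and $s,t\in[0,T]$, set
\[
\rho=\rho(t,s)=\frac{s-z}{t-z}=1-\frac{t-s}{t-z},\qquad \zeta=\zeta(t,s)=i(t-s)\rho .
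\]
Then
\begin{equation}\label{E:signs}
\im\rho=-4a_z(t)(t-s),\qquad \re\zeta=4a_z(t)(t-s)^2\ge0 ,
\end{equation}
and $\rho\notin(-\infty,0]$. We use the principal branch of $\rho^{1/2}$. Define
\[
S_bh(x)=h(bx_1,x'),\qquad A_\rho=\rho^{\frac12}\int_\R S_b\,d\omega_\rho(b),\qquad E(\zeta,\tau)=e^{\zeta\partial_1^2+i\tau\triangle'},
\]
and let $\Pi_\pm$ be the Fourier projections onto $\{\pm\xi_1>0\}$. These projections are bounded on $L^\ell(\Rn)$ for $1<\ell<\infty$. Our Green operator is
\begin{equation}\label{E:G}
G_z(t,s)=\pm A_\rho\,E(\zeta,t-s)\,\Pi_\mp\quad\text{when}\ \pm(t-s)>0,
\end{equation}
and we write
\[
\G_zF(t)=\int_0^TG_z(t,s)F(s)\,ds .
\]
In $G_z(t,0)$ we use the upper signs for all $t$, and in $G_z(t,T)$ the lower ones.

To explain this definition, put
\[
e_\xi(x)=\rho^{\frac12}\,e^{i\rho x_1\xi_1+ix'\cdot\xi'-i(t-s)(\rho\xi_1^2+|\xi'|^2)} .
\]
The Gaussian identity $e^{i(t-s)\triangle}g_z(s)=\rho^{1/2}g_z(t)$ and Galilean invariance give
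\begin{equation}\label{E:gal}
e^{i(t-s)\triangle}\big(g_z(s)e^{ix\cdot\xi}\big)=g_z(t)\,e_\xi .
\end{equation}
Suppose that $x_1>0$ and $(t-s)\xi_1<0$. By \eqref{E:signs}, the function $b\mapsto e^{ibx_1\xi_1}$ is bounded in a closed half-plane, upper or lower, which contains $\rho$. Its integral against $\omega_\rho$ is therefore $e^{i\rho x_1\xi_1}$. Hence, for $h\in\mathcal S(\Rn)$, $x_1>0$ and $\pm(t-s)>0$,
\begin{align}
G_z(t,s)h&=\pm(2\pi)^{-\frac n2}\int_{\pm\xi_1<0}e_\xi\,\hat h(\xi)\,d\xi\label{E:fourier}\\
&=\pm\, g_z(t)^{-1}e^{i(t-s)\triangle}\big(g_z(s)\Pi_\mp h\big).\label{E:conj}
\end{align}

\begin{lemma}\label{L:disp}
Let $2\le\ell<\infty$, $\gamma=\frac12-\frac1\ell$ and $\tau\in[0,T]$. Let $K(t,s)$ be any of the three families
\[
G_z(t,s),\qquad G_z(t,\tau)G_z(s,\tau)^*,\qquad G_z(\tau,t)^*G_z(\tau,s).
\]
Then, for distinct $t$, $s$, $\tau$,
\[
\|K(t,s)\|_{L^{\ell'}(\Rn)\to L^\ell(\Rn)}\le N|t-s|^{-n\gamma},
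\]
where $N$ depends only on $n$ and $\ell$.
\end{lemma}

\begin{proof}
When $\re\zeta\ge0$, $E(\zeta,t)$ is a contraction in $L^2$ and its kernel is bounded by $|\zeta|^{-\frac12}|t|^{-\frac{n-1}2}$. The norm of $S_b$ on $L^\ell$ is $|b|^{-1/\ell}$. By interpolation and Lemma \ref{L:poisson},
\begin{equation}\label{E:EA}
\|E(\zeta,t)\|_{L^{\ell'}\to L^\ell}\le|\zeta|^{-\gamma}|t|^{-(n-1)\gamma},\qquad \|A_\rho\|_{L^\ell\to L^\ell}\le N|\rho|^\gamma .
\end{equation}
Since $|\zeta|=|\rho||t-s|$, this settles the first family. For the other two we use that
\begin{equation}\label{E:refl}
|w_1+\bar w_2|\ge|w_1-w_2|,\quad\text{when}\ \re w_1\re w_2\ge0 .
\end{equation}

For the second family, let $\rho_1,\zeta_1$ and $\rho_2,\zeta_2$ correspond to the pairs $(t,\tau)$ and $(s,\tau)$. The operator is either zero or
\[
A_{\rho_1}E(\zeta_1+\bar\zeta_2,t-s)\,\Pi_\pm A_{\rho_2}^* .
\]
From $\zeta(t,\tau)=i(\tau-z)-i(\tau-z)^2/(t-z)$ and \eqref{E:refl},
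\[
|\zeta_1+\bar\zeta_2|\ge|\zeta_1-\zeta_2|=|\rho_1\rho_2|\,|t-s| ,
\]
and \eqref{E:EA} gives the bound.

For the third family, let $\rho_1,\zeta_1$ and $\rho_2,\zeta_2$ correspond to $(\tau,t)$ and $(\tau,s)$. We have $S_bE(\zeta,\cdot)=E(\zeta b^{-2},\cdot)S_b$. So, apart from a sign and a projection on each side, the operator is
\[
\bar\rho_1^{\frac12}\rho_2^{\frac12}\iint S_{b_1}^*\,E\big(\bar\zeta_1b_1^{-2}+\zeta_2b_2^{-2},\,t-s\big)\,S_{b_2}\,d\omega_{\rho_1}(b_1)\,d\omega_{\rho_2}(b_2).
\]
The norm of the integrand from $L^{\ell'}$ to $L^\ell$ is at most $|t-s|^{-(n-1)\gamma}\Phi(b_1,b_2)$, where
\[
\Phi(b_1,b_2)=|b_1b_2|^{-\frac12-\gamma}\big|\bar\zeta_1b_1^{-2}+\zeta_2b_2^{-2}\big|^{-\gamma}
=|b_1b_2|^{\gamma-\frac12}\big|\bar\zeta_1b_2^2+\zeta_2b_1^2\big|^{-\gamma}.
\]
Fix one variable in $\C\setminus\{0\}$. As a function of the other, $\Phi$ is a constant times a product of the type in Lemma \ref{L:poisson}, with total exponent $(\frac12-\gamma)+2\gamma<1$. We apply that lemma in $b_1$ at the point $\bar\rho_1$, and then in $b_2$ at $\rho_2$:
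\[
\iint\Phi\,d\omega_{\rho_1}d\omega_{\rho_2}\le N\Phi(\bar\rho_1,\rho_2)=N|\rho_1\rho_2|^{-\frac12-\gamma}|\bar\eta_1+\eta_2|^{-\gamma},\qquad \eta_j=\zeta_j/\rho_j^2 .
\]
Now $\re\eta_j=-\re\zeta_j/|\rho_j|^2\le0$. Also $\eta_1=i(\tau-z)^2/(t-z)-i(\tau-z)$, and $\eta_2$ is the same expression with $s$ in place of $t$. By \eqref{E:refl},
\[
|\bar\eta_1+\eta_2|\ge|\eta_1-\eta_2|=|t-s|/|\rho_1\rho_2| .
\]
The powers of $|\rho_1\rho_2|$ cancel and the bound follows.
\end{proof}

Given an open set $\D\subset\Hh$, we call a map from $\D\cup J$ into a Banach space \emph{regular} if it is continuous in $\D\cup J$ and holomorphic in $\D$.

\begin{lemma}\label{L:str}
There is $N_0$, depending only on $n$ and $m$, such that for all $T>0$ and $z\in\Hh\cup J$,
\[
\|G_z(\cdot,0)h\|_X+\|G_z(\cdot,T)h\|_X\le N_0\|h\|,\qquad \|\G_zF\|_X\le N_0\|F\|_Z .
\]
If $z\mapsto h_z\in L^2(\Rn)$ and $z\mapsto F_z\in Z$ are regular, then $G_z(\cdot,0)h_z$, $G_z(\cdot,T)h_z$ and $\G_zF_z$ are regular with values in $X(\Rn_+)$.
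\end{lemma}

\begin{proof}
Let $K$ be one of the families in Lemma \ref{L:disp}, and define $q_\ell$ by $2/q_\ell=n\gamma$. When $0<n\gamma<1$, the Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{E:K}
\Big\|\int_0^TK(t,s)F(s)\,ds\Big\|_{L^{q_\ell}L^\ell}\le N\|F\|_{L^{q_\ell'}L^{\ell'}} .
\end{equation}
For the second and third families, the $TT^*$ argument turns \eqref{E:K} into
\begin{equation}\label{E:hom}
\|G_z(\cdot,\tau)h\|_{L^{q_\ell}L^\ell}+\|G_z(\tau,\cdot)^*h\|_{L^{q_\ell}L^\ell}\le N\|h\|,\qquad 0\le\tau\le T .
\end{equation}
By Lemma \ref{L:disp}, both inequalities hold for $\ell=2$ as well. We need them for $\ell=r$, which is covered unless $q=2$.

Let then $q=2$, so that $r=2n/(n-2)$ and $n\ge3$. Following \cite{KT}, set
\[
B_j(F,H)=\iint_{2^j\le|t-s|<2^{j+1}}\big(K(t,s)F(s),H(t)\big)_{L^2}\,ds\,dt,\qquad j\in\mathbb Z .
\]
We claim that, for $(1/k,1/\ell)$ in a neighborhood of $(1/r,1/r)$,
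\begin{equation}\label{E:Bj}
|B_j(F,H)|\le N\,2^{j\left(1-\frac n2\left(1-\frac1k-\frac1\ell\right)\right)}\|F\|_{L^2L^{k'}}\|H\|_{L^2L^{\ell'}} .
\end{equation}
For $2\le k=\ell<\infty$, the inequality follows from Lemma \ref{L:disp} and Young's inequality. Next, \eqref{E:hom} and the $L^2$ bound for $G_z$ show that each of the three families satisfies
\[
\|K(\cdot,s)h\|_{L^{q_k}L^k}+\|K(t,\cdot)^*h\|_{L^{q_k}L^k}\le N\|h\|,\qquad 2\le k<r .
\]
Hence $|B_j(F,H)|\le N\|F\|_{L^{q_k'}L^{k'}}\|H\|_{L^1L^2}$. Cut $F$ and $H$ into time intervals of length $2^j$. Each piece of $F$ interacts with boundedly many pieces of $H$, so H\"older's inequality in time gives \eqref{E:Bj} for $\ell=2$, $2\le k<r$. The case $k=2$, $2\le\ell<r$ is symmetric. Interpolation between the three cases proves the claim.

It is shown in \cite[\S\S5--6]{KT}, by an interpolation argument which uses nothing else about the forms $B_j$, that the bounds \eqref{E:Bj} near $(1/r,1/r)$ imply
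\[
\sum_j|B_j(F,H)|\le N\|F\|_{L^2L^{r'}}\|H\|_{L^2L^{r'}} .
\]
Thus \eqref{E:K}, and with it \eqref{E:hom}, holds for $\ell=r$ in all cases.

The first term in \eqref{E:hom} gives the bounds for $G_z(\cdot,0)$ and $G_z(\cdot,T)$. With Minkowski's inequality it also bounds $\G_z$ on $L^1L^2$. The dual of the second term bounds $\G_z$ from $L^{q'}L^{r'}$ to $L^\infty L^2$, and \eqref{E:K} bounds it from $L^{q'}L^{r'}$ to $L^qL^r$.

It remains to prove continuity in $t$ and regularity in $z$. For $h\in L^\ell$, $2\le\ell<\infty$, the map $b\mapsto S_bh\in L^\ell$ is continuous for $b\ne0$ and has norm $|b|^{-1/\ell}\|h\|_{L^\ell}$. So $A_\rho$ is strongly continuous on $L^\ell$ for $\rho\in\C\setminus(-\infty,0]$. If $F\in C_0^\infty(\Rn\times(0,T))$, it follows that $G_z(t,s)F(s)\in L^2\cap L^r$ is continuous in $(z,t,s)$, up to the diagonal, on each side of $t=s$. Therefore $\G_zF$ belongs to $X$ and depends continuously on $z\in\Hh\cup J$.

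In \eqref{E:fourier} we have $|e_\xi|\le|\rho|^{1/2}$. Thus $\G_zF(x,t)$ is holomorphic in $z\in\Hh$ for each $(x,t)$ with $x_1>0$, and by Morera's theorem $\G_zF$ is regular with values in $X(\Rn_+)$. Density and the uniform bound extend this to every fixed $F\in Z$. The uniform bound and the product rule extend it to regular $F_z$. The same reasoning applies to $G_z(\cdot,0)$ and $G_z(\cdot,T)$.
\end{proof}

Cutting off $u$ near the boundary of a half-space produces a term with a derivative of $u$, which we do not control. The next lemma deals with it. Set
\[
\lambda(z)=\min_{s,t\in[0,T]}\re\big(\rho(t,s)^{\frac12}\big) .
\]
This is a continuous function from $\Hh\cup J$ to $(0,1]$. Since $\rho(t,s)^{-1}=\rho(s,t)$, we also have $\re\rho^{-1/2}\ge\lambda(z)$. Clearly $|\rho|^{-1/2}\le1/\lambda(z)$.

\begin{lemma}\label{L:sep}
Let $\de>0$ and $\Sigma=\{-2\de<x_1<-\de\}$. The operator $F\mapsto\G_z\partial_1F$ extends from $C_0^\infty(\Sigma\times(0,T))$ to $L^1([0,T],L^2(\Sigma))$, with
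\[
\|\G_z\partial_1F\|_{X(\Rn_+)}\le N\lambda(z)^{-3}\|F\|_{L^1L^2},\qquad N=N(n,m,T,\de).
\]
It takes regular maps to regular maps.
\end{lemma}

\begin{proof}
Let $h\in C_0^\infty(\Sigma)$, $\tilde h=e^{i(t-s)\triangle'}h$ and $x_1>0$. By \eqref{E:fourier},
\[
G_z(t,s)h(x)=\pm\frac{\rho^{1/2}}{2\pi}\int_{\pm\xi_1<0}e^{i\rho x_1\xi_1-i(t-s)\rho\xi_1^2}\Big(\int_{-2\de}^{-\de}e^{-iy\xi_1}\tilde h(y,x')\,dy\Big)d\xi_1 .
\]
The inner integral is entire in $\xi_1$ and decreases rapidly in $\im\xi_1\ge0$. Put $\theta=|\arg\rho|<\pi$. The exponential in front of it has modulus at most $1$ in the sector $\frac{\pi+\theta}2\le\arg\xi_1\le\pi$ when $t>s$, and in the sector $0\le\arg\xi_1\le\frac{\pi-\theta}2$ when $t<s$. In both cases we may move the contour to the ray $\xi_1=i\kappa\rho^{-1/2}$, $\kappa>0$. We get
\begin{gather*}
G_z(t,s)h(x)=\int_{-2\de}^{-\de}k(x_1,y)\,\tilde h(y,x')\,dy,\\
k(x_1,y)=\frac1{2\pi i}\int_0^\infty e^{-\kappa(\rho^{1/2}x_1-\rho^{-1/2}y)+i(t-s)\kappa^2}d\kappa .
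\end{gather*}
Here $|\partial_yk|\le\lambda(z)^{-3}(x_1+\de)^{-2}$. Replacing $h$ by $\partial_1h$ and integrating by parts,
\[
|G_z(t,s)\partial_1h(x)|\le\lambda(z)^{-3}(x_1+\de)^{-2}\int_{-2\de}^{-\de}|e^{i(t-s)\triangle'}h(y,x')|\,dy .
\]

When $n\ge2$, there is $\tilde q>q$ such that $(\tilde q,r)$ is a Strichartz pair in dimension $n-1$. So $e^{i(t-s)\triangle'}$ maps $L^2(\R^{n-1})$ into $L^\infty L^2\cap L^qL^r$ on $[0,T]$, uniformly in $s$. When $n=1$ this factor is absent. The estimate now follows from Minkowski's inequality in $y$ and $s$. It is locally uniform in $z$, so regularity follows from Lemma \ref{L:str} by density.
\end{proof}

We come to the main lemma. Set $\e_0=1/(2N_0)$, a number which does not depend on $T$. By \eqref{E:discs} and \eqref{E:g},
\begin{equation}\label{E:outside}
\Hh\setminus K_0=\{z\in\Hh:a_z(0)<\beta^{-2}\},\qquad \Hh\setminus K_T=\{z\in\Hh:a_z(T)<\alpha^{-2}\}.
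\end{equation}
From now on, $\D$ is the unbounded component of $\Hh\setminus(K_0\cup K_T)$.

\begin{lemma}\label{L:main}
Let $\de>0$, $L\ge0$, $d=\max\{L,2\de\}$ and $\Omega=\{x_1>-2\de\}$. Assume that $V\in Y(\Omega)$, that $\|\mathbf 1_{\{x_1>L\}}V\|_Y\le\e_0$, and that $u\in X(\Omega)$ solves \eqref{E:eq} with $M(u)<+\infty$. Then, for all $z\in\D$,
\begin{equation}\label{E:main}
\|u/g_z\|_{X(\Rn_+)}\le N\lambda(z)^{-3}\Big(1+\frac1{\im z}\Big)\,e^{\frac{d^2}{4\im z}}\left(M(u)+\|u\|_{X(\Omega)}\right),
\end{equation}
where $N$ depends on $n$, $m$, $T$, $\de$ and $\|V\|_{Y(\Omega)}$. If moreover $T/\alpha\beta>1/4$, then $u\equiv0$ in $\{x_1>d\}\times[0,T]$.
\end{lemma}

\begin{proof}
Take a smooth function $\chi(x_1)$ which increases from $0$ to $1$, with $\chi'$ compactly supported in $(-2\de,-\de)$. Extend $v=\chi u$ and $V$ by zero to $\Rn\times[0,T]$. Then $v\in X$ and
\[
(\partial_t-i\triangle)v=iVv+i\chi''u-2i\partial_1(\chi'u).
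\]
Set $W=\mathbf 1_{\{x_1>L\}}V$ and $f_z=v/g_z$. We have
\begin{equation}\label{E:source}
g_z^{-1}(\partial_t-i\triangle)v=iWf_z+P_z+\partial_1Q_z ,
\end{equation}
with
\[
P_z=i\big((V-W)v+\chi''u\big)g_z^{-1}+2i\chi'u\,\partial_1(g_z^{-1}),\qquad Q_z=-2i\chi'u\,g_z^{-1}.
\]
These two functions vanish for $|x_1|>d$. Hence they are regular in $\Hh\cup J$, with values in $Z$ and in $L^1([0,T],L^2(\Sigma))$ respectively. For $z\in\D\cup J$, \eqref{E:outside} gives
\[
|f_z(0)|\le e^{x_1^2/\beta^2}|v(0)|,\qquad |f_z(T)|\le e^{x_1^2/\alpha^2}|v(T)| .
\]
The right hand sides are in $L^2(\Rn)$, so $f_z(0)$ and $f_z(T)$ are regular in $\D\cup J$ by dominated convergence. By Lemmas \ref{L:str} and \ref{L:sep},
\[
\psi_z=G_z(\cdot,0)f_z(0)-G_z(\cdot,T)f_z(T)+\G_zP_z+\G_z\partial_1Q_z
\]
is regular in $\D\cup J$ with values in $X(\Rn_+)$. For $z\in\D$ we have $a_z(t)\le1/(4\im z)$ and $|\partial_1(g_z^{-1})|\le|x_1||g_z|^{-1}/(2\im z)$. So the norm of $\psi_z$ is bounded by the right hand side of \eqref{E:main}.

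By \eqref{E:holder} and Lemma \ref{L:str}, the operator $f\mapsto i\G_z(Wf)$ has norm at most $1/2$ on $X(\Rn_+)$ and preserves regularity. Therefore
\[
\phi_z=\sum_{j\ge0}(i\G_zW)^j\psi_z
\]
is regular in $\D\cup J$, and $\|\phi_z\|_{X(\Rn_+)}\le2\|\psi_z\|_{X(\Rn_+)}$. To prove \eqref{E:main}, we show that $\phi_z=f_z$ in $\Rn_+\times[0,T]$.

Suppose first that $z\in J$. Then $|g_z|=1$, $f_z\in X$, and the right hand side $F_z$ of \eqref{E:source} is in $L^1H^{-1}$. Moreover $\rho>0$, and \eqref{E:gal} shows that on all of $\Rn$
\[
U(t,s):=g_z(t)^{-1}e^{i(t-s)\triangle}g_z(s)=\rho^{\frac12}S_\rho\,E(\zeta,t-s).
\]
This operator is bounded on $H^{-1}$ and commutes with $\Pi_\pm$, and $G_z(t,s)=\pm U(t,s)\Pi_\mp$. Duhamel's formula for $v$, from each end of $[0,T]$, reads
\begin{align*}
f_z(t)&=U(t,0)f_z(0)+\int_0^tU(t,s)F_z(s)\,ds\\
&=U(t,T)f_z(T)-\int_t^TU(t,s)F_z(s)\,ds .
\end{align*}
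Apply $\Pi_-$ to the first line, $\Pi_+$ to the second, and add. The result is
\[
f_z=\psi_z+i\G_z(Wf_z),\ \text{in}\ \Rn_+\times[0,T].
\]
Thus $f_z=\phi_z$ there, when $z\in J$.

Now let $\varphi\in C_0^\infty(\Rn_+\times(0,T))$. Since $\varphi$ has compact support, $\iint f_z\varphi\,dxdt$ is regular in $\Hh\cup J$, regardless of the decay of $u$. So $\iint(f_z-\phi_z)\varphi\,dxdt$ is regular in $\D\cup J$ and vanishes on $J$. The set $\D$ is connected and contains all points of $\Hh$ of large modulus. By Schwarz reflection across an interval of $J$, this function vanishes in $\D$. Hence $f_z=\phi_z$ in $\Rn_+\times[0,T]$ for all $z\in\D$, and \eqref{E:main} is proved.

Finally, let $T/\alpha\beta>1/4$. A line strictly separates $K_0$ from $K_T$. It crosses the segment $(0,T)$ and its upper half lies in $\D$. The open segment does not meet the discs. It follows that for each $t_0\in(0,T)$, the point $z=t_0+i\e$ is in $\D$ when $\e>0$ is small.

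For this $z$ and $t\in[0,T]$ we have $\e\le|t-z|\le2T$. The argument of $t-z$ lies in $[-\pi+\theta_0,-\theta_0]$, where $\theta_0=\arcsin(\e/2T)$. So $|\rho|\ge\e/2T$ and $|\arg\rho^{1/2}|\le\frac\pi2-\theta_0$, which give $\lambda(z)\ge(\e/2T)^{3/2}$. Since $a_z(t_0)=1/4\e$, \eqref{E:main} implies
\[
\|e^{(x_1^2-d^2)/4\e}\,u(t_0)\|_{L^2(\Rn_+)}=O(\e^{-11/2}),\quad\text{as}\ \e\to0 .
\]
Thus $u(t_0)=0$ in $x_1>d$. The times $0$ and $T$ follow by continuity.
\end{proof}

The last lemma is used for existence. Fix $z\in\Hh$, set $w=e^{a_z(t)x_+^2}$, and let $X_w\subset X$ and $Z_w\subset Z$ be the spaces with norms $\|wu\|_X$ and $\|wF\|_Z$.

\begin{lemma}\label{L:right}
There is a bounded linear operator $\mathcal R:Z_w\to X_w$ such that $(\partial_t-i\triangle)\mathcal RF=F$ in $\Rn\times(0,T)$, with the following property. If $V\in\V(\Rn)$ and $V_L(x,t)=V(x_1-L,x',t)$, then $I-i\mathcal RV_L$ is invertible on $X_w$ for all large $L$. The same is true when $V$ is a real $2\times2$ matrix with entries in $\V(\Rn)$, acting on $\C=\R^2$.
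\end{lemma}

\begin{proof}
Constants here may depend on $z$ and $T$. On $[0,T]$, $a_z$ is bounded and has a positive minimum $\mu$. Write $F=\sum_{j\ge0}F_j$, with
\[
F_0=\mathbf 1_{\{x_1>0\}}F,\qquad F_j=\mathbf 1_{\{-j<x_1\le1-j\}}F,\quad j\ge1 ,
\]
and let $g^j(x,t)=g_z(x_1+j,x',t)$. Then $|F_j/g^j|\le Nw|F_j|$. Define
\[
F^\pm=\sum_{j\ge0}g^j\,\Pi_\pm(F_j/g^j)
\]
and
\[
\mathcal RF(t)=\int_0^te^{i(t-s)\triangle}F^-(s)\,ds-\int_t^Te^{i(t-s)\triangle}F^+(s)\,ds .
\]
Since $\sum_j|g^j|\le N$, H\"older's inequality gives, for $\ell=2$ and $\ell=r'$,
\[
\|F^\pm(s)\|_{L^\ell}^\ell\le N\sum_j\|\Pi_\pm(F_j/g^j)(s)\|_{L^\ell}^\ell\le N\|wF(s)\|_{L^\ell}^\ell .
\]
By the Strichartz estimates, $\|\mathcal RF\|_X\le N\|F\|_{Z_w}$. Also $(\partial_t-i\triangle)\mathcal RF=F^-+F^+=F$.

We still have to insert the weight in $x_1>0$. By \eqref{E:conj} and density, $\mathcal RF_j/g^j$ coincides in $x_1>-j$ with the image of $F_j/g^j$ under a translate of $\G_z$. In $x_1>0$ we have $w|g^j|\le e^{-\mu j^2}$. So Lemma \ref{L:str} gives
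\[
\|w\mathcal RF_j\|_{X(\Rn_+)}\le Ne^{-\mu j^2}\|F\|_{Z_w}.
\]
Summing in $j$, we see that $\mathcal R:Z_w\to X_w$ is bounded.

We claim that the norm of $u\mapsto V_L\,i\mathcal R(V_Lu)$ from $X_w$ to $Z_w$ tends to zero as $L\to+\infty$. By \eqref{E:holder} and the definition of $\V$, we may assume that $|V|\le B\,\mathbf 1_{\{|x_1|\le B\}}$ for some $B$. If $L\ge2B$, then $F=V_Lu$ is supported in $x_1>0$, and $|w\mathcal RF|=|\G_z(F/g_z)|$ there. In \eqref{E:fourier}, use Plancherel's theorem in $x'$, the Cauchy--Schwarz inequality in $\xi_1$ and \eqref{E:signs}. This gives
\[
\int|G_z(t,s)h(x_1,x')|^2dx'\le\frac{|\rho|}{4\pi x_1|\im\rho|}\,\|h\|^2\le\frac{N\|h\|^2}{x_1|t-s|},\qquad x_1>0 .
\]
We integrate over $|x_1-L|\le B$. As $|t-s|^{-1/2}$ is integrable,
\[
\|wV_L\,i\mathcal R(V_Lu)\|_{L^1L^2}\le N_BL^{-\frac12}\|wu\|_{L^\infty L^2},
\]
which proves the claim. For large $L$ the square of $i\mathcal RV_L$ has then norm less than $1$ on $X_w$, and $I-i\mathcal RV_L$ is invertible. Only the size of $V$ was used, so the argument applies to matrices.
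\end{proof}

\section{Proofs of Theorems \ref{T:1}, \ref{T:2}, \ref{T:3} and \ref{T:4}}

A potential in $\V(\Omega)$ is the sum of a bounded function which vanishes for large $|x_1|$ and a function of arbitrarily small norm in $Y(\Omega)$. Hence, given $\e>0$:
\begin{enumerate}
\item[(a)] there is $L\ge0$ such that $\|\mathbf 1_{\{x_1>L\}}V\|_{Y(\Omega)}\le\e$;
\item[(b)] $[0,T]$ is a finite union of closed intervals $I$ with $\|\mathbf 1_{\{t\in I\}}V\|_{Y(\Omega)}\le\e$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T:1}]
A translation in $x_1$ preserves the hypotheses, provided that we increase $\alpha$ and $\beta$ slightly. So we may assume that $\Omega\supset\{x_1>-2\}$. By (a) and Lemma \ref{L:main} with $\de=1$, there is $d_0$ such that $u\equiv0$ in $\{x_1>d_0\}\times[0,T]$.

Let $I$ be one of the intervals in (b), with $\e=\e_0$. Let $c'\in\R$ and $\de>0$ satisfy $\{x_1>c'-2\de\}\subset\Omega$, and move the origin to $x_1=c'$. At the ends of $I$ the solution vanishes for large $x_1$, so the decay hypothesis holds there with $\alpha$ and $\beta$ as small as we wish. Since $\e_0$ is independent of the length of the time interval, Lemma \ref{L:main} applies on $I$ with $L=0$. In the original variables, it gives $u\equiv0$ in $\{x_1>c'+2\de\}\times I$. These sets cover $\Omega\times[0,T]$.
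\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
We may assume that $M(u)<+\infty$. The Strichartz estimates, \eqref{E:holder} and (b) give $\|u\|_X\le N\|u(0)\|\le NM(u)$. This takes care of $x_1\le0$.

The radical axis of the circles $\partial K_0$ and $\partial K_T$ passes through $T/2$ and $z_*$. Its part above $z_*$ misses both discs, and so it lies in $\D$. Apply \eqref{E:main} with $\de=1$ and $L$ given by (a), and let $z$ tend to $z_*$ along that line. The right hand side stays below $NM(u)$, because $z_*\in\Hh$. Fatou's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Choose $z\in K_0\cap K_T$. Then $z\in\Hh$ and, by \eqref{E:outside}, $a_z(0)\ge\beta^{-2}$ and $a_z(T)\ge\alpha^{-2}$. Thus $M$ is finite on $X_w$. Fix a nonzero $\varphi\in\mathcal S(\R^{n-1})$, a constant when $n=1$, and set
\[
h_j(x,t)=(t-z)^{-\frac12}\,e^{\frac{i(x_1+j)^2}{4(t-z)}}\,e^{it\triangle'}\varphi(x'),\qquad j\ge1 .
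\]
These are linearly independent free waves. They belong to $X_w$, since the modulus of their Gaussian factor is at most $w^{-1}e^{-2a_z(t)jx_1}$ in $x_1>0$.

With $L$ as in Lemma \ref{L:right}, the functions $\tilde u_j=(I-i\mathcal RV_L)^{-1}h_j$ are linearly independent elements of $X_w$, and $(\partial_t-i\triangle)\tilde u_j=iV_L\tilde u_j$. Their translates $\tilde u_j(x_1+L,x',t)$ solve \eqref{E:eq}. They are again in $X_w$, because $w$ is nondecreasing in $x_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:4}]
Take $p=m=\frac{n+2}2$, so that $q=r=2+\frac4n$. The difference $u_1-u_2\in X$ solves \eqref{E:eq} with
\[
V=\frac{\F(u_1)-\F(u_2)}{u_1-u_2},
\]
where we set $V=0$ at the points where $u_1=u_2$. Let $U=|u_1|+|u_2|$ and $\eta>0$. As $D\F(0)=0$, the function $V\mathbf 1_{\{U\le\eta\}}$ tends to zero uniformly with $\eta$. On the other hand,
\[
|V|\mathbf 1_{\{U>\eta\}}\le N_\eta U^\sigma\in L^{\frac{n+2}2}(\Rn\times[0,T]).
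\]
So $V\in\V(\Rn)$, and the first part follows from Theorem \ref{T:1}.

For the converse, note that the class \eqref{E:class} is $X$ when $\sigma=4/n$. A cutoff near the origin writes $D\F(u)$ as a uniformly small function plus a continuous function bounded by $N|u|^{4/n}$. Composition with the latter is continuous from $L^{2+\frac4n}$ to $L^{\frac{n+2}2}$. Hence $u\mapsto D\F(u)$ is continuous from $X$ to the matrices with entries in $\V(\Rn)$. By \eqref{E:holder},
\[
\Psi(v)=\F(u_1+v)-\F(u_1)=\int_0^1D\F(u_1+\theta v)\,v\,d\theta
\]
is a $C^1$ map between the real Banach spaces $X_w$ and $Z_w$, with $D\Psi(0)=D\F(u_1)$. Here $z$ is chosen as in the proof of Theorem \ref{T:2}.

As in that proof, it is enough to find $u_2$ after translating $u_1$ far to the right. By Lemma \ref{L:right}, the map $v\mapsto v-i\mathcal R\Psi(v)$ then has an invertible derivative at $0$. For small $\e\ne0$, the inverse function theorem gives $v\in X_w$ with
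\[
v-i\mathcal R\Psi(v)=\e h_1 .
\]
Then $v\ne0$, $M(v)<+\infty$, and $u_2=u_1+v$ solves \eqref{E:nls}.
\end{proof}

\begin{remark}\label{R:scat}
Let $\F(u)=\pm|u|^{4/n}u$, and let $u_1,u_2\in C([0,+\infty),L^2(\Rn))$ be solutions with finite norm in $L^{2+\frac4n}(\Rn\times[0,+\infty))$. In the defocusing case every $L^2$ datum generates such a solution \cite{Do}. The limits $u_j^+=\lim_{t\to+\infty}e^{-it\triangle}u_j(t)$ exist in $L^2$, and $u(0)\mapsto\widehat{u^+}$ is a non-linear version of the Fourier transform. It obeys Hardy's theorem with the original constant:

\smallskip
\emph{If $e^{x_+^2/\beta^2}(u_1(0)-u_2(0))$ and $e^{4\xi_+^2/\alpha^2}(\widehat{u_1^+}-\widehat{u_2^+})$ are in $L^2(\Rn)$ and $\alpha\beta<4$, then $u_1\equiv u_2$.}
\smallskip

Indeed, the conformal transformation
\[
v_j(y,s)=(1-s)^{-\frac n2}e^{-\frac{i|y|^2}{4(1-s)}}\,u_j\Big(\frac y{1-s},\frac s{1-s}\Big),\qquad 0\le s<1,
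\]
preserves the equation and the $L^{2+\frac4n}$ norm. By the Strichartz estimates, $v_j$ extends to $C([0,1],L^2(\Rn))$. The identity $|e^{it\triangle}f(x)|=(2t)^{-\frac n2}|(e^{i|\cdot|^2/4t}f)^\wedge(x/2t)|$ shows that
\[
|(v_1-v_2)(y,1)|=2^{-\frac n2}\big|(\widehat{u_1^+}-\widehat{u_2^+})(y/2)\big| ,
\]
and Theorem \ref{T:4} applies with $T=1$.
\end{remark}

\begin{remark}
Theorem \ref{T:1} contains a local uniqueness result across convex surfaces, of the type proved for bounded potentials in \cite{Is}. Let $B$ be a ball centered at the origin and $V\in\V(\Rn)$. Suppose that $u\in X(B)$ solves \eqref{E:eq} in $B\times[0,T]$ and vanishes where $x_1>-|x'|^2$. For small $\de>0$, its extension by zero is a solution in $\{x_1>-\de\}\times[0,T]$. So $u$ vanishes near $\{0\}\times[0,T]$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CF} B. Cassano, L. Fanelli, \emph{Sharp Hardy uncertainty principle and Gaussian profiles of covariant Schr\"odinger evolutions}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2213--2233.

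\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CW} T. Cazenave, F. B. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990), 807--836.

\bibitem{CP} M. Cowling, J. F. Price, \emph{Generalisations of Heisenberg's inequality}, Lecture Notes in Math. 992, Springer, 1983, 443--449.

\bibitem{Do} B. Dodson, \emph{Defocusing nonlinear Schr\"odinger equations}, Cambridge Tracts in Math. 217, Cambridge Univ. Press, 2019.

\bibitem{EKPV06} L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, \emph{On uniqueness properties of solutions of Schr\"odinger equations}, Comm. Partial Differential Equations \textbf{31} (2006), 1811--1823.

\bibitem{EKPV08} L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, \emph{Hardy's uncertainty principle, convexity and Schr\"odinger evolutions}, J. Eur. Math. Soc. \textbf{10} (2008), 883--907.

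\bibitem{EKPV10} L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, \emph{The sharp Hardy uncertainty principle for Schr\"odinger evolutions}, Duke Math. J. \textbf{155} (2010), 163--187.

\bibitem{EKPV12} L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, \emph{Uniqueness properties of solutions to Schr\"odinger equations}, Bull. Amer. Math. Soc. \textbf{49} (2012), 415--442.

\bibitem{FSWZZ} L. Fanelli, Y. Song, Y. Wang, J. Zheng, R. Zhou, \emph{Magnetic uncertainty in variable geometry}, arXiv:2604.20794.

\bibitem{FLY} S. Federico, Z. Li, X. Yu, \emph{On the uniqueness of variable coefficient Schr\"odinger equations}, arXiv:2211.03740.

\bibitem{FM} A. Fern\'andez-Bertolin, E. Malinnikova, \emph{Dynamical versions of Hardy's uncertainty principle: a survey}, Bull. Amer. Math. Soc. \textbf{58} (2021), 357--375.

\bibitem{FS} X.-M. Fu, T. Sun, \emph{Compactly supported real scalar potentials realizing the Hardy uncertainty endpoint for Schr\"odinger evolutions}, arXiv:2609.20202.

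\bibitem{Ha} G. H. Hardy, \emph{A theorem concerning Fourier transforms}, J. London Math. Soc. \textbf{8} (1933), 227--231.

\bibitem{IK} A. D. Ionescu, C. E. Kenig, \emph{$L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations}, Acta Math. \textbf{193} (2004), 193--239.

\bibitem{Is} V. Isakov, \emph{Carleman type estimates in an anisotropic case and applications}, J. Differential Equations \textbf{105} (1993), 217--238.

\bibitem{Je} T. Jensen, \emph{Unique continuation and Hardy's uncertainty principle for hyperbolic Schr\"odinger equations}, arXiv:2510.09202.

\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, \emph{On unique continuation for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{56} (2003), 1247--1262.

\bibitem{KoTa} H. Koch, D. Tataru, \emph{Sharp counterexamples in unique continuation for second order elliptic equations}, J. Reine Angew. Math. \textbf{542} (2002), 133--146.

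\bibitem{MSZ} C. Miao, Y. Song, R. Zhou, \emph{Geometric uncertainty principles for Schr\"odinger evolutions on negatively curved manifolds}, arXiv:2605.17233.

\bibitem{Na} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. \textbf{5} (1994), 663--717.

\bibitem{SU} J. Sylvester, G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.

\bibitem{Zh} B.-Y. Zhang, \emph{Unique continuation properties of the nonlinear Schr\"odinger equation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 191--205.

\end{thebibliography}

\end{document}
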